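# JORDAN DECOMPOSITION OF BLOCKS AT EVERY PRIME

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected reductive group over $\overline{\mathbb F}_p$ with a Frobenius endomorphism $F$, and let $\ell\ne p$ be any prime, good or bad. Let $s\in G^{*F}$ be a semisimple $\ell'$-element with connected centralizer, and let $H$ be dual to $C_{G^*}(s)$. We construct a bijection from the unipotent $\ell$-blocks of $H^F$ to the $\ell$-blocks of $G^F$ in series $(s)$ which preserves heights, defect groups and Brauer categories. If $Z(G)$ is connected and $[G,G]$ is simply connected, corresponding blocks are isotypic. The comparison of defect groups holds without any connectedness hypothesis.

## Introduction

Throughout, "block" means $\ell$-block. By Broué and Michel [8], each block of $G^F$ belongs to the series of a semisimple $\ell'$-element $s$ of $G^{*F}$. Let $H$ be dual to $C^\circ_{G^*}(s)$. We want to compare these blocks with the unipotent blocks of $H^F$.

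When $C_{G^*}(s)$ is a Levi subgroup, Lusztig induction gives an isotypy (Broué [5]), a Morita equivalence (Bonnafé–Rouquier [2]) and a splendid Rickard equivalence (Bonnafé–Dat–Rouquier [1]). These results do not reach isolated elements, for which $H$ need not even be a subgroup of $G$.

Enguehard [13, Theorem 1.4] treated all $s$. He obtained a bijection of blocks preserving heights, defect groups and Brauer categories. He assumes that $\ell$ is odd, that $\ell\ge5$ in exceptional types, and that $\ell\geq 7$ in type $E_8$; the prime $2$ is treated separately for classical types. He also assumes the Mackey formula, since proved by Cotner [10]. At bad primes, Kessar and Malle [17, 18] determined the blocks and their characters, up to some ambiguities in type $E_8$, and Ruhstorfer [23] studied the defect groups of $2$-blocks. Srinivasan [26] constructed perfect isometries for certain isolated blocks of classical groups.

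Our Theorem 1.4 goes further in two directions.

* For connected $C_{G^*}(s)$ it removes every restriction on $\ell$. In particular it compares the Brauer categories of the isolated blocks of exceptional groups at bad primes.
* It strengthens the bijection of characters to an isotypy. To our knowledge, this was not known for general isolated blocks even at good primes.

It has two limitations. When $C_{G^*}(s)$ is not connected we compare only defect groups, so for good primes [13] remains stronger in that case. We also prove no Morita equivalence. The natural route to one combines endoscopy for Hecke categories [21, 24] with categorical traces; see Eteve [14] and his *Jordan decomposition, categorical traces and Deligne–Lusztig theory*, cited there, which we have not been able to consult. A Morita equivalence would give a perfect isometry, but would not by itself give the local statements proved here.

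Part 1 contains the key observation: every finite $\ell$-subgroup of $H$ lies in a Levi subgroup of $H$ that is also a Levi subgroup of $G$. This replaces both the classification of blocks used in [13] and homotopy-theoretic comparisons such as [4]. Part 2 shows that Jordan decomposition commutes with generalized decomposition maps. Part 3 treats Brauer categories, by an induction modelled on that of Cabanes and Enguehard [9, Chapters 21–22]. The Appendix handles two centralizers in $E_8$, using the method of norms and uniform projections of [7] and [13].

## 1. Background. The theorem

### 1.1. Notations and terminology

**1.1.1. Finite groups.** Fix a large enough $\ell$-modular system $(K,\mathcal O,k)$, and identify blocks with their idempotents. Let $x\in G^F$ be an $\ell$-element and $f$ a class function on $G^F$. The function $d^xf$ on $C_G^\circ(x)^F$ takes the value $f(xu)$ at $\ell$-regular $u$ and vanishes elsewhere. The adjoint of $d^x$ is written $t^x$ or $t^x_G$. Its image consists of the functions supported on the $\ell$-section of $x$.

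A bijective isometry between the virtual characters of two sums of blocks is *perfect* if it commutes with $d^1$ and matches the $\mathcal O$-valued class functions. It then induces a bijection of blocks [6, 1.5, 4.1]. An *isotypy* [6, 4.6] consists of an identification of fusion systems on a common defect group $D$, together with perfect isometries $I_x$ ($x\in D$) between the corresponding blocks of centralizers. These must depend only on $\langle x\rangle$ and satisfy $d^xI_1=I_xd^x$ blockwise.

**1.1.2. Connected subpairs** (cf. [9, §21.1]). If $Q$ is a finite $\ell$-subgroup of $G$, then $C_G^\circ(Q)$ is reductive and $C_G(Q)/C_G^\circ(Q)$ is an $\ell$-group. So for $Q\le G^F$, the blocks of $C_G(Q)^F$ are the orbit sums $\bar e$ of the blocks $e$ of $C^\circ_G(Q)^F$.

For $Q'\le Q$ of index at most $\ell$, write $(Q',e')\lhd(Q,e)$ if $e'$ is $Q$-stable and $\mathrm{Br}_Q(e')e=e$. Given $e$, there is exactly one such $e'$. Then $(Q',\bar e')\le(Q,\bar e)$ is an inclusion of Brauer subpairs.

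**1.1.3. Pairs.** Let $T$ be an $F$-stable maximal torus of $G$, with root datum $(X,Y,\Phi,\Phi^\vee)$ and Weyl group $W$. Let $\theta$ be the $\ell'$-character of $T^F$ attached to $s$. We view it also as a character of $Y$, through the norm map. The group $H$ has maximal torus $T$ and roots
$$\Phi_H=\{\alpha\in\Phi:\theta(\alpha^\vee)=1\},$$
and $\theta$ extends to a linear character of $H^F$. We call $(G,H)$ a *pair* if the stabilizer of $\theta$ in $W$ is $W_H$, that is, if $C_{G^*}(s)$ is connected.

As in the theory of endoscopy, an embedding of a maximal torus $T'$ of $H$ in $G$ is *admissible* if it is a conjugation $T'\to T$ in $H$ followed by a conjugation in $G$. "Rational" means commuting with $F$. By Lang's theorem, the rational admissible embeddings $j$ of an $F$-stable $T'$ form one $G^F$-orbit. The resulting $(jT',\theta)$ are exactly the tori with character in the series $(s)$. The admissible embeddings and $\theta$ are part of the data of a pair.

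If $M_H\supseteq T'$ is an $F$-stable Levi subgroup of $H$, its *closure* is $M=C_G(jZ^\circ(M_H))$. Then $(M,M_H)$ is a pair, called a *Levi pair*. We call $M_H$ *common* if $M$ has the same roots as $M_H$. In that case admissible embeddings of tori extend to isomorphisms from $M_H$ onto Levi subgroups of $G$, again called admissible. These form one $G$-orbit with stabilizer $Z(M)$. So rational ones exist, and they are unique up to $G^F$-conjugacy when $Z(G)$ is connected.

We say that $\theta$ is *isolated* if the closure of $H$ is $G$, and *central* if $\Phi_H=\Phi$.

Write $CF(G,\theta)$ for the span of $\mathcal E_\ell(G^F,s)$, $e_\theta$ for the corresponding idempotent, and $CF(H)$ for the span of $\mathcal E_\ell(H^F,1)$. A prime, as in $CF'(H)$, denotes the image of $d^1$. Lusztig induction $R$ carries no sign, and $\epsilon_G=(-1)^{\mathbb F_q\text{-rank}}$.

### 1.2. Centralizers of $\ell$-subgroups

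Let $Q$ be a finite $\ell$-subgroup of a connected reductive group $L$, and let $S$ be a maximal torus of $C^\circ_L(Q)$. Take a chief series $1=Q_0<\dots<Q_n=Q$. Put $S_n=S$, and let $S_i$ be the centralizer of $S_{i+1}$ in $C_L^\circ(Q_i)$.

By Steinberg's theorem [12, 1.8], $S_i$ is a maximal torus of $C^\circ_L(Q_i)$ lying in a $Q_{i+1}$-stable Borel subgroup. Thus $T=S_0$ is normalized by $Q$, and $S=(T^Q)^\circ$. We call $T$ *adapted* to $(Q,S)$. Summing over $Q$ shows:

**(1.2.0)** *Two $Q$-invariant $\ell'$-characters of $Y(T)$ that agree on $Y(S)$ are equal.*

**1.2.1. Proposition.** *Let $(G,H)$ be a pair, $Q$ an $\ell$-subgroup of $H^F$, and $S$ an $F$-stable maximal torus of $C_H^\circ(Q)$. Then $C_H(S)$ is a common Levi subgroup containing $Q$.*

*Proof.* Take $T$ adapted to $(Q,S)$, and let $\alpha\in\Phi$ be trivial on $S$. For a $W$-invariant scalar product, $\alpha^\vee$ is orthogonal to $Y(S)=Y^Q$. Hence $\sum_{y\in Q}y\alpha^\vee=0$. Since $Q$ acts through $W_H$, it fixes $\theta$, so $\theta(\alpha^\vee)^{|Q|}=1$. As $\theta$ has $\ell'$-order, $\alpha\in\Phi_H$. ∎

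**1.2.2. Proposition.** *Let $L$ be a common Levi subgroup of a pair $(G,H)$, identified with its image under a rational admissible embedding. Let $Q\le L^F$ be an $\ell$-subgroup. Then $(C^\circ_G(Q),C_H^\circ(Q))$, with the restriction of $\theta$, is a pair in which $C_L^\circ(Q)$ is a common Levi subgroup.*

*Proof.* The group $C^\circ_L(Q)$ is the centralizer of $Z^\circ(L)$ in each of the two groups. So an $F$-stable maximal torus $S$ of it is maximal in both. Take $T\subseteq L$ adapted to $(Q,S)$.

(a) *Roots.* The Lie algebra of $C_G^\circ(Q)$ is $\mathfrak g^Q$. Its roots $a=\alpha|_S$ therefore correspond bijectively to the $Q$-orbits $O\ni\alpha$ in $\Phi$ such that $Q_\alpha$ acts trivially on $\mathfrak g_\alpha$.

At each step of the chief series, a new coroot is the sum of an orbit of old ones, or twice that sum. The doubling occurs only for $\ell=2$ [12, 1.8]. So $a^\vee$ is $\sum_{\alpha\in O}\alpha^\vee$ times a power of $\ell$. Hence $\theta(a^\vee)=1$ if and only if $O\subseteq\Phi_H$.

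It remains to see that, for $\alpha\in\Phi_H$, the group $Q_\alpha$ acts on $\mathfrak g_\alpha$ and $\mathfrak h_\alpha$ by the same character. The stabilizer of $\alpha$ in $N_L(T)$ is generated by $T$ and the standard lifts $n_\beta$ of the reflections in the roots $\beta\perp\alpha$ of $L$. The element $n_\beta$ acts on $\mathfrak g_\alpha$ by $-1$ if $\alpha+\beta\in\Phi$, and by $1$ otherwise; likewise for $H$. So the two characters differ by a sign character, which settles odd $\ell$.

If $\ell=2$ and $\alpha+\beta\in\Phi$, then $2(\alpha+\beta)^\vee=\alpha^\vee+\beta^\vee$. As $\theta$ has odd order, $\alpha+\beta\in\Phi_H$, and the characters agree.

(b) *The stabilizer of $\theta$.* Let $n\in C_G^\circ(Q)$ normalize $S$ and fix $\theta|_S$. It normalizes every $S_i$, hence $T$. By (1.2.0) it fixes $\theta$, so its image in $W$ lies in $W_H$. A suitable lift $n'\in N_H(T)$ then acts on $C_L(S)$ exactly as $n$ does, and so centralizes $Q$.

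By 1.1.2, the index of $W(C^\circ_H(Q))$ in the stabilizer of $\theta|_S$ is thus a power of $\ell$. It is also prime to $\ell$, because $\theta$ has $\ell'$-order [13, 1.2.4(a)]. ∎

### 1.3. Jordan decomposition in $\mathrm{Irr}(G^F)$

We collect the published results that we use.

**(1.3.1)** Let $Z(G)$ be connected. A *Jordan map* is a linear map $I:CF(H)\to CF(G,\theta)$ such that $\epsilon_G\epsilon_HI$ is a bijection on irreducible characters and $IR_{T'}^H\eta=R_{T'}^G(\theta\eta)$ for all characters $\eta$ of $\ell$-power order of tori $T'^F$.

Jordan maps exist [19, 4.23], [20]. They multiply degrees by $\pm|G^F|_{p'}/|H^F|_{p'}$, and commute with translation by $z\in Z(G)^F$ up to the scalar $\theta(z)$. If all components of $H$ are classical, without triality, characters are determined by their uniform projections [11, 6.3]. The Jordan map is then unique.

**(1.3.2)** Let $M$ be an $F$-stable Levi subgroup with $C_{G^*}(s)\subseteq M^*$. Then $R_M^G:CF(M,\theta)\to CF(G,\theta)$ is a perfect isometry [5, 2.3]. The corresponding part of the cohomology of the Deligne–Lusztig variety lies in a single degree [2]. For arbitrary Levi subgroups, Lusztig induction and restriction preserve $\mathcal O$-valued functions [5].

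**(1.3.3)** The Mackey formula holds [10, Theorem 1.1]. Suppose that $Z(G)$ is connected, that $G$ has at most one $F$-orbit of components not of type $A$, and that $H$ is classical without triality. Then Jordan decomposition commutes with Lusztig induction in the series concerned [16, Theorems 4.7.2, 4.7.5]. Applying this to $G$ and to a regular embedding of $H$, the unique Jordan maps satisfy $IR_{M_H}^H=R_M^GI_M$ for every Levi pair.

**(1.3.4)** For an $\ell$-element $x$ of an $F$-stable Levi subgroup $M$,
$$R_M^G\,t^x_M=t^x_G\,R_{C^\circ_M(x)}^{C^\circ_G(x)}$$
[9, 21.4]. By [8], $CF(G,\theta)$ is the sum of the spaces $t^xCF'(C_G^\circ(x),\theta')$, where $(T',\theta')$ lies in the series $(s)$ and $x\in T'^F$.

**(1.3.5)** In the setting of 1.2.2, let $Q'\le Q$ have index $\ell$, and write $e_\theta^Q$ for the idempotent of the local pair. Then $\mathrm{Br}_Q(e_\theta^{Q'})e_\theta^Q=e_\theta^Q$. For the unipotent idempotents, $\mathrm{Br}_Q(e^{Q'}_1)=e_1^Q$. This is [1, Theorem 4.14], applied to the last step of a chief series through $Q'$.

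### 1.4. Theorem

*Let $G$ be a connected reductive group defined over $\mathbb F_q$, let $\ell$ be any prime different from $p$, let $s\in G^{*F}$ be a semisimple $\ell'$-element, and let $H$ be dual to $C^\circ_{G^*}(s)$.*

*(A) Assume that $C_{G^*}(s)$ is connected. There is a bijection $b\mapsto Jb$ from the unipotent blocks of $H^F$ onto the blocks of $G^F$ in series $(s)$ with the following properties.*

*(A.1) There is a height preserving bijection $J:\mathrm{Irr}(b)\to\mathrm{Irr}(Jb)$ with $(J\chi)(1)\,|H^F|_{p'}=\chi(1)\,|G^F|_{p'}$.*

*(A.2) Some isomorphism between defect groups of $b$ and $Jb$ is an isomorphism of fusion systems. In particular the Brauer categories are equivalent.*

*(B) If $Z(G)$ is connected, $J$ can be chosen to be a Jordan decomposition and a perfect isometry. If moreover $[G,G]$ is simply connected, then $J$ belongs to an isotypy between $b$ and $Jb$.*

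*(C) For arbitrary $s$, the defect groups of any block of $G^F$ in series $(s)$ are isomorphic to those of a unipotent block of $H^F$.*

*Proof.* Let $Z(G)$ be connected. Proposition 2.3.1 gives a perfect Jordan map $I$; put $J=\epsilon_G\epsilon_HI$. It induces a bijection of blocks. By the degree formula it preserves defects of characters, hence heights. Proposition 3.3.1 gives (A.2). It also identifies the subpairs so that the local isometries of Proposition 2.3.1 form an isotypy. The remaining case of (A), and (C), are Proposition 3.3.2. ∎

## 2. Jordan maps and decomposition maps

### 2.1. Basic pairs

Call $G$ *basic* if it is an $F$-stable Levi subgroup of a group with connected centre whose derived subgroup is simply connected and rationally irreducible. Then $Z(G)$ is connected, and at most one $F$-orbit of components is not of type $A$. The torsion of $Y/\mathbb Z\Phi_H^\vee$ is prime to $\ell$, so centralizers of $\ell$-elements are connected in both $G$ and $H$.

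Suppose that $\theta$ is isolated but not central. The extended Dynkin diagrams leave two possibilities.

* The *ordinary* case: $H$ is classical without triality, $\ell$ is good for $H$, and $Z(H)/Z(G)$ and $Z(H^*)/Z(G^*)$ are $\ell'$-groups.
* The *special* case: $G$ has type $E_8$ and $H$ has type $E_7A_1$ or $E_6A_2$. Removing a direct torus factor and a restriction of scalars, we then assume $G=E_8$.

Define a Jordan map $I=I_G$ by induction on $\dim G$.

1. If $\theta$ is not isolated, $I=R_M^GI_M$, where $M$ is the closure of $H$.
2. If $\theta$ is central, $I$ is multiplication by $\theta$.
3. In the ordinary case, $I$ is the unique Jordan map.
4. In the special case, $I$ is the map of Proposition 4.1.

In each case $I$ commutes with multiplication by the characters of $\ell$-power order of $(G/[G,G])^F$. If the pair is not special, then for every Levi pair
$$IR_{M_H}^H=R_M^GI_M. \tag{2.1.1}$$
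This follows from transitivity and induction in case 1, is clear in case 2, and is (1.3.3) in case 3. In the special case, (2.1.1) holds on functions vanishing at all $\ell$-regular elements, by Proposition 4.1.

### 2.2. The local isometries

Let $G$ be basic and let $x\in H^F$ be an $\ell$-element. Transport it to $G$ by a rational admissible embedding of a torus containing it. By 1.2.2, $(C_G(x),C_H(x))$ is a pair.

Let $M_H=C_H(Z^\circ(C_H(x)))$, with closure $M$. Then $\theta$ is isolated in $M$, and $C_H(x)$ lies in no proper Levi subgroup of $M_H$. By 2.1, one of the following holds:

* (α) $M_H=M$;
* (β) $x\in Z(M)$;
* (γ) the pair is special, $M=G$ and $x\ne1$.

Let $I_{M,x}$ be multiplication by $\theta$ in case (α), and $I_M$ in case (β). Put $I_x=R_{C_M(x)}^{C_G(x)}I_{M,x}$. In case (γ), $I_x$ is given by Proposition 4.2. Note that $I_1=I$, and that $I_x$ depends only on $\langle x\rangle$.

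**2.2.1. Proposition.** *The map $I_x:CF(C_H(x))\to CF(C_G(x),\theta)$ is a perfect isometry, and*
$$I\,t_H^x=t_G^x\,I_x\ \text{ on } CF'(C_H(x)),\qquad e_\theta\, d^xI=I_x\,d^x\ \text{ on }CF(H).$$

*Proof.* The second formula is the adjoint of the first. We use induction on $\dim G$. The case where $\theta$ is central is clear.

(a) Suppose $M\ne G$. Then $I_x$ is perfect, by induction and (1.3.2). Since $C_H(x)\subseteq M_H$, we get from (1.3.4), (2.1.1) and induction
$$It^x_H=IR_{M_H}^Ht^x_{M_H}=R_M^GI_Mt^x_{M_H}=R_M^Gt_M^xI_{M,x}=t_G^xI_x .$$
In the special case $x\neq1$ here, so (2.1.1) does apply.

(b) Suppose $M=G$ and the pair is special. The formula is then contained in Propositions 4.1 and 4.2.

(c) Suppose $M=G$ and the pair is ordinary. Then $x$ lies in $Z=Z(G)^F_\ell$. As $I$ commutes with translations by $Z$, it suffices to show that $Id^1=d^1I$.

Let $P$ denote, on either group, the projection onto the functions supported on the sections of elements of $Z$. By (a) and (1.3.4), $I$ maps the kernel of $P$ onto the kernel of $P$. So $IP=PI$. For unipotent characters $\lambda,\mu$ of $H^F$ we have
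$$\langle d^1\lambda,\mu\rangle=|Z|^{-1}\langle P\lambda,\mu\rangle ,$$
and the same holds for $I\lambda,I\mu$. Hence
$$\langle d^1\chi,\psi\rangle=\langle d^1I\chi,I\psi\rangle \tag{2.2.2}$$
for unipotent $\chi,\psi$. It also holds for their twists by linear characters of $\ell$-power order. These account for the series $\mathcal E(H^F,t)$ with $t$ a central $\ell$-element.

If $t$ is not central, $C_{H^*}(t)$ is a proper Levi subgroup. Each $\chi\in\mathcal E(H^F,t)$ is then Lusztig induced, up to sign, from a proper Levi subgroup. So $Id^1\chi=d^1I\chi$, by (2.1.1) and induction. As $d^1$ is self-adjoint, (2.2.2) holds for all $\chi,\psi$.

(d) It remains to show that $I$ is perfect when $\theta$ is isolated. The $\mathcal O$-valued functions in the image of $d^1$ are the $\mathcal O$-combinations of the $d^1\chi$. So $I$ matches them, and likewise their translates by $Z$. On the other sections, $I$ and $I^{-1}$ preserve $\mathcal O$-valued functions, by the two formulas and the perfectness of $I_x$. ∎

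### 2.3. Arbitrary pairs

Let $Z(G)$ be connected, with $G$ not a torus. For each rationally irreducible component $G_i$ of $[G,G]$, choose an extension $\hat G_i$ of $Z(G)G_i$ by a central torus, with simply connected derived subgroup. Each $\hat G_i$ is basic. The product map $\hat G=\prod\hat G_i\to G$ is onto, and its kernel $N$ is a central torus (cf. [13, 3.3.7]).

**2.3.1. Proposition.** *If $Z(G)$ is connected, there is a perfect Jordan map $I$ commuting with multiplication by the characters of $\ell$-power order of $(G/[G,G])^F$. If also $[G,G]$ is simply connected, there are perfect isometries $I_x$ with $e_\theta d^xI=I_xd^x$.*

*Proof.* The tensor product of the maps $I_{\hat G_i}$ commutes with translations by $N^F$. It therefore restricts to the functions inflated from $H^F=\hat H^F/N^F$, and the restriction satisfies the criterion in 1.1.1.

If $[G,G]$ is simply connected, $C_G(x)$ and $C_H(x)$ are connected. They are the quotients by $N$ of the centralizers of a lift of $x$. So the local isometries descend in the same way. ∎

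**2.3.2. Proposition.** *Let $\pi:G_1\to G_2$ be a rational morphism which is either an embedding with image containing $[G_2,G_2]$, or a quotient by a central torus. Let $\theta_1=\theta_2\circ\pi$, and assume that $(G_1,H_1)$ is a pair.*

*(a) Composition with $\pi$ is a bijection $\mathcal E(G_2^F,\theta_2)\to\mathcal E(G_1^F,\theta_1)$. The map $b\mapsto\pi(b)e_{\theta_2}$ is a compatible bijection between the blocks in these series.*

*(b) For $\ell$-subgroups of a common Levi subgroup, the bijections (a) of the local pairs preserve and reflect the relation $\lhd$.*

*The same statements hold for the unipotent blocks of $H_1$ and $H_2$.*

*Proof.* (a) The case of a quotient is standard. For an embedding, the stabilizer of $\theta_1$ in $W$ fixes $\theta_2$. So every nontrivial character $\eta$ of $G_2^F/G_1^F$ moves the series of $\theta_2$, and this gives the bijection of characters.

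Each block $b$ in series $\theta_1$ meets $\mathcal E(G_1^F,\theta_1)$ [9, 9.12], so it is $G_2^F$-stable. The blocks covering $b$ are permuted transitively by the $\eta$ of $\ell'$-order. Exactly one of them is therefore in series $\theta_2$.

(b) Block idempotents are supported on $\ell'$-elements, and an $\ell'$-element centralizes $Q$ if and only if its image centralizes $\pi Q$. So $\pi$ commutes with the Brauer morphisms on these idempotents. By (1.3.5),
$$\mathrm{Br}_{\pi Q}\big(\pi(e')e^{\pi Q'}_{\theta_2}\big)\,\pi(e)e^{\pi Q}_{\theta_2}=\pi\big(\mathrm{Br}_Q(e')e\big)e^{\pi Q}_{\theta_2},$$
and (b) follows. For $H_1,H_2$, apply this with $\theta=1$. ∎

**2.3.3. The bijection $J$.** Let $(G,H)$ be any pair. Take a regular embedding $G\to\tilde G$ and transport the map of 2.3.1 by 2.3.2. After removing the sign, we obtain a bijection $J:\mathcal E(H^F,1)\to\mathcal E(G^F,\theta)$ and a compatible bijection $J$ of blocks.

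These bijections depend only on the pair and on $\ell$. Indeed, rule 1 of 2.1 holds for $J$, up to sign, and reduces us to isolated $\theta$. Then $J\lambda$ is determined by its uniform projection and by its restrictions to the components where $\theta$ is central or special. Those restrictions are prescribed by rules 2 and 4.

In particular, $J$ is compatible with isomorphisms of pairs, with direct products, and with the morphisms of 2.3.2. On unipotent characters, $I_x$ equals $\pm J$ for the pair $(C_G(x),C_H(x))$. This follows from rule 1 in cases (α) and (β). In case (γ) these characters are uniform.

## 3. Brauer categories

In this part, $L$ is an $F$-stable common Levi subgroup, identified with its image under a rational admissible embedding. For every $\ell$-subgroup $Q$ of $L^F$, 1.2.2 and 2.3.3 define $J$ on the unipotent blocks of $C_H^\circ(Q)^F$.

### 3.1. Inclusion of subpairs

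**3.1.1. Proposition.** *Let $(G,H)$ be a pair, and let $Q'\le Q\le L^F$ be $\ell$-subgroups with $|Q:Q'|\le\ell$. If $(Q',e')\lhd(Q,e)$ in $H^F$, with $e,e'$ unipotent, then $(Q',Je')\lhd(Q,Je)$ in $G^F$.*

*Proof.* We use induction on $\dim[G,G]$. By 2.3.2 we may pass to a regular embedding and then to the cover $\hat G$. The embedding of $L$ extends and lifts, and $Q,Q'$ are replaced by the Sylow $\ell$-subgroups of their preimages. In a direct product everything is computed factor by factor, using the projections of $Q$ and $Q'$.

So assume that $G$ is basic, that $[G,G]$ is rationally irreducible, and that $Q=Q'\langle y\rangle\neq Q'$.

(a) *$\theta$ is central.* Then $J$ is the twist by $\theta$ at every level, and the claim is clear.

(b) *$\theta$ is not isolated.* Let $M\supseteq L$ be the closure of $H$. By induction, the images $c',c$ of $e',e$ for the pair $(M,H)$ satisfy $(Q',c')\lhd(Q,c)$. By rule 1, $Je'$ and $Je$ are obtained from $c'$ and $c$ by (1.3.2). Let $(Q',f')\lhd(Q,Je)$. We must show that $f'=Je'$.

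Fix a parabolic subgroup with Levi complement $M$. Let $V'$ and $V$ be the resulting Deligne–Lusztig varieties for $C_M^\circ(Q')\subseteq C_G^\circ(Q')$ and for $C_M^\circ(Q)\subseteq C_G^\circ(Q)$. The element $y$ acts on $V'$ by conjugation, and $V'^y$ is a disjoint union of translates of $V$ [1, Proposition 3.5].

Rickard's complex $\mathcal C$ of $V'$ is a complex of $\ell$-permutation modules, whose Brauer quotient at $y$ is the complex of $V'^y$ [22]. So the Brauer quotient of $f'\mathcal Cc'$ contains the $(Je,c)$-component of the complex of $V'^y$ as a direct summand. This component has nonzero Euler characteristic, because by (1.3.2) all translates contribute in the same degree and $V$ itself contributes.

The Brauer character of the Brauer quotient at an $\ell'$-element $u$ is the character of $f'\mathcal Cc'$ at $yu$. Hence $f'H_c^*(V',K)c'\ne0$. By (1.3.2) again, $f'=Je'$.

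(c) *$\theta$ is isolated and not central, and $\ell$ divides $|Z([G,G])^F|$.* There are two cases:

* $G$ has type $E_7$, $\ell=2$, and $H$ has type $A_5A_2$;
* $G$ has type $E_6^\varepsilon(q^m)$, $\ell=3$ divides $q^m-\varepsilon$, and $H$ has type $A_5^\varepsilon A_1$.

In both, the principal block is the only unipotent block of $H^F$ [9, 21.14, 22.9]. By (1.3.5) and Brauer's third main theorem, the same holds for each $C_H^\circ(Q)^F$. So $Je=e_\theta^Q$ and $Je'=e_\theta^{Q'}$, and (1.3.5) concludes.

(d) *$\ell$ does not divide $|Z([G,G])^F|$.* Every $\ell$-subgroup of $G^F$ then lies in $Z(G)^F_\ell\times[G,G]^F$. We may replace $Q$ and $Q'$ by their projections to $[G,G]^F$.

If $Q'\ne1$, choose $1\ne z\in Q'\cap Z(Q)$. It is not central in $G$, and $C_L(z)$ is connected and contains $Q$. Induction applies to the pair $(C_G(z),C_H(z))$.

If $Q'=1$, then $Q=\langle y\rangle$. Take $0\ne f\in CF'(C_H(y))$ in the block $e$. By Brauer's second main theorem $t_H^yf$ lies in $e'$, so $It^y_Hf$ lies in $Je'$. By 2.2.1 this function equals $t_G^yI_yf$, and $I_yf$ is nonzero and lies in $Je$. The same theorem gives $(1,Je')\lhd(Q,Je)$. ∎

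### 3.2. Conjugacy of subpairs

**3.2.1. Proposition.** *Assume that $Z(G)$ is connected. For $i=1,2$, let $\rho_i:P\to L^F$ be a homomorphism from a finite $\ell$-group, and let $e_i$ be a unipotent block of $C_H^\circ(\rho_i)^F$. Then $(\rho_1,e_1)$ and $(\rho_2,e_2)$ are $H^F$-conjugate if and only if $(\rho_1,Je_1)$ and $(\rho_2,Je_2)$ are $G^F$-conjugate.*

*Proof.* A *chart* for $\rho:P\to H^F$ consists of an $F$-stable maximal torus $S$ of $C_H^\circ(\rho)$ and a rational admissible embedding $\iota$ of $L_S=C_H(S)$. Charts exist by 1.2.1. A chart yields a homomorphism $\iota\rho$ and a pair $(C_G^\circ(\iota\rho),C_H^\circ(\rho))$. The given identification of $L$ restricts to charts for $\rho_1$ and $\rho_2$.

(a) Fix a chart and identify $L_S$ with its image. Let $w\in W(C_H^\circ(\rho),S)$ have representatives $n_H\in C_H^\circ(\rho)$ and $n_G\in C^\circ_G(\rho)$. *We claim that $n_H$ and $n_G$ induce the same automorphism of $L_S$.*

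Since $S$ is central in $L_S$, we may assume that $w$ is a reflection. The embedding $\mathrm{ad}(n_H)$ of $L_S$ is admissible, so it equals $\mathrm{ad}(n_Gl)$ for some $l\in G$. This $l$ centralizes $S$ and $\rho(P)$. Thus $l$ lies in $C_{L_S}(\rho)$, whose quotient by $S$ is an $\ell$-group.

We have $[n_G,l]\in C_G^\circ(\rho)\cap L_S=S$, and $n_G^2,n_H^2\in S$. Hence $l^2$ acts trivially on $L_S$. For odd $\ell$ this proves the claim.

For $\ell=2$, work in each simple factor of $G/Z(G)$. Outside type $G_2$, the ratios of squared root lengths are powers of $2$. As $\theta$ has odd order, $\Phi_H$ is a closed subsystem. Whenever $\Phi_H$ is closed, $H$ is a subgroup of $G$ compatibly with the chart, and we can take $n_G=n_H$.

The only remaining case is $H$ of type $A_2$ with $G$ of type $G_2$. There either $L_S$ is a torus or $N_H(L_S)=L_S$, and there is nothing to prove.

(b) *Every $F$-stable maximal torus $S'$ of $C_H^\circ(\rho)$ belongs to a chart giving the same homomorphism and the same pair as $(S,\iota)$.* Write $S'={}^hS$ with $h\in C_H^\circ(\rho)$, and put $n_H=h^{-1}F(h)$. Choose $g\in C_G^\circ(\iota\rho)$ with $g^{-1}F(g)=n_G$. By (a), $\mathrm{ad}(g)\,\iota\,\mathrm{ad}(h)^{-1}$ is rational, and it has the required properties.

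For a given $S$, the embedding $\iota$ is unique up to $G^F$-conjugacy. So the homomorphism and the pair do not depend on the chart, up to $G^F$-conjugacy. By 2.3.3 this proves the "only if" part.

(c) Conversely, suppose the images are conjugate. After conjugating one chart, both equal $(\rho,f)$. The two local pairs then define the same series of $C^\circ_G(\rho)^F$, the one containing $f$.

By (b) and 1.1.3, we may choose charts $(S_i,\iota_i)$ with $\iota_i\rho_i=\rho$ that carry $(S_i,\theta)$ to one and the same torus $S$ with the same character. Both $\iota_i$ have image $C_G(S)$. On a torus of $C_G(S)$ adapted to $(\rho(P),S)$, the two transports of $\theta$ agree, by (1.2.0).

Since $W_H$ is the stabilizer of $\theta$, the isomorphism $\iota_2^{-1}\iota_1$ is induced on maximal tori by an element of $H$. Correcting that element by an element of a torus, we get $\iota_2^{-1}\iota_1=\mathrm{ad}(h)$ on all of $L_{S_1}$. The possible $h$ form an $F$-stable coset of the connected group $Z(L_{S_1})$, so we can take $h\in H^F$.

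Now $h$ carries $\rho_1$ to $\rho_2$ and the first local pair to the second. By 2.3.3 it carries $e_1$ to $e_2$. ∎

### 3.3. Fusion systems

**3.3.1. Proposition.** *Assume that $Z(G)$ is connected. Let $b$ be a unipotent block of $H^F$ with defect group $D$. A rational admissible embedding of a common Levi subgroup containing $D$ identifies $D$ with a defect group of $Jb$, and identifies the two fusion systems. Corresponding subpairs are related by $J$.*

*Proof.* Such a Levi subgroup $L$ exists by 1.2.1. Let $(D,\bar e_D)$ be a maximal $b$-subpair. For each $Q\le D$, choose a chain of subgroups from $Q$ to $D$ with steps of index $\ell$. Descending along it by $\lhd$ gives a block $e_Q$ with $(Q,\bar e_Q)\le(D,\bar e_D)$. These blocks are unipotent by (1.3.5).

By 3.1.1,
$$(1,Jb)\le(Q,\overline{Je_Q})\le(D,\overline{Je_D}).$$
The last subpair is maximal, because $b$ and $Jb$ have the same defect.

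An injective homomorphism $\psi:Q\to D$ belongs to the fusion system of $b$ if and only if some $h\in H^F$ induces $\psi$ and carries $\bar e_Q$ to $\bar e_{\psi Q}$. Multiplying $h$ by an element of the centralizer, we may require it to carry $e_Q$ to $e_{\psi Q}$. The same description holds in $G^F$, with the blocks $Je_Q$. The two conditions are equivalent by 3.2.1. ∎

**3.3.2. Proposition.** *Assertions (A) and (C) of Theorem 1.4 hold without assuming that $Z(G)$ is connected.*

*Proof.* Take a regular embedding $G\subseteq\tilde G$ and an $\ell'$-extension $\tilde\theta$ of $\theta$. Then $H\subseteq\tilde H$ and $\tilde H/H=\tilde G/G$. Put $\Gamma=\tilde G^F/G^F=\tilde H^F/H^F$.

A block $B$ of $G^F$ in series $(s)$ is covered by some $\tilde B=J\tilde b$. Let $b$ be the unipotent block covered by $\tilde b$, and let $\tilde D$ be the common defect group given by 3.3.1. Admissible embeddings commute with the maps to $\tilde G/G$, so $\tilde D\cap H^F=\tilde D\cap G^F$. Call this group $D$. It is a defect group of $b$ and of a $\tilde G^F$-conjugate of $B$. This proves (C).

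Now let $C_{G^*}(s)$ be connected. By 2.3.2, $b\mapsto B$ is a bijection. The nontrivial $\ell'$-characters of $\Gamma$ move the series of $\tilde b$ and of $\tilde B$, while $J$ commutes with the characters of $\ell$-power order. Restrictions to $H^F$ and to $G^F$ are multiplicity free [13, 1.3.4]. So corresponding orbits of characters have equally many constituents, with degrees in the required ratio. This gives (A.1).

By 2.3.2(b), the fusion system of $B$ on $D$ consists of those morphisms of the fusion system of $\tilde B$ that are induced by $G^F$. For $Q\le D$, the map $C^\circ_{\tilde G}(Q)\to\tilde G/G$ is onto, and its kernel has an $\ell$-group of components. So $\tilde G^F/G^FC^\circ_{\tilde G}(Q)^F$ is an $\ell$-group. Hence every $\ell'$-automorphism of $Q$ in the larger system lies in the smaller one. Also, $D$ contains the focal subgroup of the larger system.

The smaller system is therefore the unique saturated subsystem of $\ell$-power index on $D$ [3, Theorem 4.3]. The same argument applies to $b$ and $\tilde b$, and (A.2) follows. ∎

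## 4. Appendix. The two special pairs

Let $G=E_8$. Then $H$ is a subgroup $H_1A$, where $(H_1,A)$ has type $(E_7,A_1)$ or $(E_6,A_2)$. The order $r$ of $\theta$ is $2$ or $3$ respectively, so $r\ne\ell,p$.

The isogeny $H\to H_{1,\mathrm{ad}}\times A_{\mathrm{ad}}$ has degree $r$, prime to $\ell$. It therefore identifies $CF(H)$ with a tensor product, whose irreducible characters we write $\lambda\otimes\nu$. The same holds for Levi subgroups and centralizers. On $A_{\mathrm{ad}}$ and its Levi subgroups all class functions are uniform. For a proper Levi subgroup $A'$ of $A$, the group $H_1A'$ is a common Levi subgroup.

Call two distinct unipotent characters of $H_1^F$ *twins* if they have the same uniform projection. By [19, Chapter 4], the twins are the following, with $\omega^3=1\neq\omega$.

* In type $E_6$ or ${}^2E_6$: the pair $E_6[\omega^{\pm1}]$, or ${}^2E_6[\omega^{\pm1}]$.
* In type $E_7$: the pairs $\{\phi_{512,11},\phi_{512,12}\}$ and $\{E_7[\pm\xi]\}$, and two pairs in the Harish-Chandra series of $E_6[\omega^{\pm1}]$.

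Except for these last two pairs, the difference $\delta$ of two twins is a combination of characteristic functions of cuspidal character sheaves. On the adjoint group, these are supported on elements whose semisimple part has order $3$ in type $E_6$ and order $4$ in type $E_7$ (Lusztig and Shoji [25]; see [15, §§5–6]). So $\delta$ vanishes on $\ell$-singular elements.

**4.1. Proposition.** *There is a Jordan map $I$, depending only on the pair and on $\ell$, which commutes with $d^1$ and satisfies (2.1.1) on functions vanishing at all $\ell$-regular elements.*

*Proof.* (a) *An isometry $I^\natural$.* Let $T_w$ run over the $F$-stable maximal tori of $A$, and put $K_w=H_1T_w$. The functions $R_{K_w}^Hf$ with $f\in CF(K_w)$ span $CF(H)$. Set
$$I^\natural R_{K_w}^Hf=R_{K_w}^G(\theta f).$$

In the Mackey formula for the scalar product of two right-hand sides, the term indexed by $g$ vanishes unless $\theta$ and ${}^g\theta$ agree on a common maximal torus. That forces $g\in H$. The remaining terms form the Mackey formula in $H$. So $I^\natural$ is a well-defined isometry, and it commutes with $d^1$.

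It satisfies (2.1.1) for every proper Levi pair. Indeed, for $M_H=M_1A'$ the space $CF(M_H)$ is spanned by functions induced from the common Levi subgroups $M_1T_w$. On these, the identity follows from transitivity and (2.1.1) for $M$.

A non-unipotent character of $\mathcal E_\ell(H^F,1)$ is either induced, up to sign, from a proper Levi subgroup, or lies in an isolated series with centralizer of type $A$ and is uniform. In both cases its image under $I^\natural$ is, up to sign, irreducible. So there is a Jordan map $I$ agreeing with $I^\natural$ on these characters. Put $U=I^{-1}I^\natural$.

(b) *Unipotent characters.* Let $A'$ be a maximal proper $F$-stable Levi subgroup of $A$, and $\nu'$ a unipotent character of $A'^F$. Write $R_{A'}^A\nu'=\sum m_\nu\nu$. Up to signs of the basis, the vectors $(m_\nu)$ are
$$(1,1),\ (1,-1)\quad\text{for }A_1;\qquad (1,1,0),\ (0,1,1),\ (1,-1,1)\quad\text{for }A_2.$$
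The last vector in each list comes from the Coxeter torus $T_c$. Let $V$ be the line it spans. The other vectors span $V^\perp$.

The map $U$ sends $\lambda\otimes\sum m_\nu\nu$ to a virtual character with the same norm and the same uniform projection. This must be $\sum m_\nu\lambda_\nu\otimes\nu$, where each $\lambda_\nu$ is $\lambda$ or its twin. So $U$ fixes $\lambda\otimes\nu$ when $\lambda$ has no twin.

For twins $\lambda,\lambda'$, orthogonality gives $\lambda_\nu\neq\lambda'_\nu$. Hence $U$ fixes each $(\lambda+\lambda')\otimes\nu$. With $\delta=\lambda-\lambda'$, it changes the signs of some coordinates of each $\delta\otimes(m_\nu)$.

Composing $I$ with the transposition $\lambda\otimes\nu\leftrightarrow\lambda'\otimes\nu$ changes the sign of one coordinate. Using such transpositions and the fact that $U$ is orthogonal, we arrange that $U=1$ on $\delta\otimes V^\perp$. Then $U=\pm1$ on $\delta\otimes V$.

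For the two non-cuspidal $E_6$-pairs in type $E_7$ the sign is $+$. Let $g$ be Harish-Chandra induced from $E_6[\omega]$, so that $g$ contains exactly one member of each of these pairs. By (a), $I^\natural(g\otimes1)$ is a virtual character. The sign $-$ would give it a coefficient $\frac12$.

(c) *Normalization.* Suppose that the sign is $-$ and that $\ell$ divides $|T_c^F|$. Then apply the transpositions for all $\nu$, which replaces $U$ by $-U$ on $\delta\otimes(V\oplus V^\perp)$. In this case the other tori of $A$ have $\ell'$-order, since $\ell\ne r$.

Now $I$ is determined: it agrees with $I^\natural$ on the $V$-part if $\ell$ divides $|T_c^F|$, and on the $V^\perp$-part otherwise. The $(-1)$-eigenspace of $U$ is spanned by functions $\delta\otimes R_{T_w}^A1$ with $T_w^F$ an $\ell'$-group. These vanish on $\ell$-singular elements. So $U$ commutes with $d^1$ and fixes every function vanishing on the $\ell$-regular elements. The proposition follows from (a). ∎

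**4.2. Proposition.** *In case (γ) of 2.2, put $C=C_H(x)$ and $C'=C_G(x)$. There is a perfect isometry $I_x:CF(C)\to CF(C',\theta)$, depending only on $\langle x\rangle$, with $It_H^x=t^x_GI_x$ on $CF'(C)$.*

*Proof.* The element $x$ lies in $H_1$ and is isolated there. So either $\ell=3$ and $H_1=E_7$, or $\ell=2$ and $H_1=E_6$. In both cases $C=C_1A$ has type $A_5A_2A_1$, and $Z(C)_\ell=\langle x\rangle$. Define
$$I_xR_{C_1T_w}^Cf=R_{C_1T_w}^{C'}(\theta f).$$
As in 4.1(a), this is a well-defined isometry commuting with $d^1$. It is onto, because Jordan decomposition [20] shows that the two spaces have the same dimension. The formula $It_H^x=t_G^xI_x$ follows from (1.3.4) and 4.1.

Write $E_{A'}=R_{A'}^A\,{}^*\!R_{A'}^A$. On uniform functions on $A$, the identity equals
$$\tfrac12(E_{T_1}+E_{T_c})\quad\text{for }A_1,\qquad E_{A'}+\tfrac13(E_{T_c}-E_{T_1})\quad\text{for }A_2 .$$
Here $T_1$ is the diagonal torus and $A'$ has semisimple rank one. So $I_x$ is a $\mathbb Z[1/r]$-combination of the maps $R_{C_1A''}^{C'}\circ\theta\circ{}^*\!R^C_{C_1A''}$, with $A''$ a proper Levi subgroup of $A$. Hence its matrix has entries in $\mathbb Z[1/r]$. By (1.3.2), both $I_x$ and its adjoint preserve $\mathcal O$-valued functions.

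It remains to show that the entries are integers. Let $\Lambda$ be $\mathbb Z[1/\ell]$ with the $|G^F|$-th roots of unity adjoined. Call a class function *integral* if it is a $\Lambda$-combination of characters. By Brauer's characterization of characters, the maps $d^y$ and $t^y$, and restriction to an $\ell$-section, preserve integrality. Since $\Lambda\cap\mathbb Z[1/r]=\mathbb Z$, it suffices to show that $I_xf$ is integral for every integral $f\in CF(C)$ supported on the section of one $\ell$-element $y$.

If $y$ is central in $C$, we translate and assume $y=1$. Then $I_xf=d^xIt^x_Hf$ is integral.

Otherwise $N=C_C^\circ(y)$ is a proper Levi subgroup of $C$. By (1.3.4), $f=\ell^{-a}R_N^Cf'$ for some $a\geq0$ and some integral $f'$. Let $M_H=C_H(Z^\circ(N))$, with closure $M$, so that $N=C_{M_H}(x)$. Case (α) or (β) holds for $x$ in this proper Levi pair. So $I_{M,x}$ sends characters to characters up to sign, and commutes with Lusztig induction.

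Testing on the functions induced from the common Levi subgroups $(N\cap C_1)T_w$, as in 4.1(a), gives $I_xR_N^C=R_{C_M(x)}^{C'}I_{M,x}$. Therefore $I_xf$ is integral. ∎
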